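\documentclass[reqno,12pt,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pick}{\operatorname{Pick}}

\begin{document}

\title[Failure of $C^2$ rigidity]{Failure of $C^2$ rigidity for analytic critical circle maps}
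\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Real-analytic critical circle maps with the same criticality and the same rotation number of bounded type are $C^{1+\alpha}$ conjugate for some $\alpha>0$. Guarino, Martens and de Melo conjectured that such maps need not be $C^2$ conjugate. We prove this conjecture, with the golden mean as rotation number and any sufficiently large odd criticality $d$. In fact, the best exponent $\alpha$ tends to zero as $d\to\infty$. For every odd $d\geq3$, including the cubic case, we show that the conjugacy need not be $C^\infty$. The proof reverses the principle that fast convergence of renormalization yields a smooth conjugacy, and bounds the speed of convergence by means of a trace formula. The results extend to multicritical circle maps whose critical points are all cubic (Corollary \ref{coro}).
\end{abstract}

\maketitle

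\section{Introduction}

This paper is about the regularity of conjugacies between \emph{critical circle maps}. By this we mean orientation preserving real-analytic circle homeomorphisms with exactly one critical point. The order of that point is an odd integer $d\geq3$, the \emph{criticality}. De Faria and de Melo \cite{dFdM,dFdM2} proved that two such maps with the same criticality and the same rotation number of bounded type are conjugate by a $C^{1+\alpha}$ diffeomorphism, for some $\alpha>0$.

For analytic circle diffeomorphisms with these rotation numbers the conjugacy is analytic \cite{H}, and it is natural to ask how much of this survives the critical point. In the introduction of \cite{GMdM}, Guarino, Martens and de Melo state the expectation that some pair of real-analytic critical circle maps, with the same criticality and the same bounded type rotation number, is not $C^2$ conjugate. We show that such pairs exist.

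\subsection{Main results} Let $\gamma=(\sqrt5-1)/2$ be the golden mean.

\begin{maintheorem}\label{thmA}
There is a universal constant $C>0$ with the following property. Let $\alpha\in(0,1)$, let $d$ be odd, and let $m\geq1$ be an integer such that
\[
m+4\;\leq\; d\,\exp\Big(-\frac{C}{\alpha}\log\frac2\alpha\Big).
\]
Then there is a continuous $m$-parameter family of real-analytic critical circle maps, with criticality $d$ and rotation number $\gamma$, no two of which are $C^{1+\alpha}$ conjugate. In particular, $C^2$ rigidity fails at the golden mean for every sufficiently large odd $d$.
\end{maintheorem}

Thus the best H\"older exponent in the theorem of de Faria and de Melo is at most of order $\log\log d/\log d$. Our second result has no restriction on the criticality.

\begin{maintheorem}\label{thmB}
For every odd $d\geq3$ there are an integer $r$ and a continuous one-parameter family of real-analytic critical circle maps, with criticality $d$ and rotation number $\gamma$, no two of which are $C^r$ conjugate.
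\end{maintheorem}

We do not prove that one can take $r=2$ when $d=3$; see Remark \ref{remcubic}.

Most earlier work goes in the positive direction. The conjugacy is $C^1$ for every irrational rotation number \cite{KY,KT}, and rigidity extends to finitely smooth maps \cite{GdM,GMdM}. The known negative results are the $C^\infty$ examples of de Faria and de Melo \cite[Section 5]{dFdM} and the analytic examples of Avila \cite{Av}, in which the conjugacy is not $C^{1+\alpha}$ for any $\alpha>0$. Both constructions need unbounded partial quotients. For analytic maps of bounded type, we know of no earlier proof that the conjugacy can fail to be $C^\infty$.

\subsection{Maps with several cubic critical points} Estevez and Guarino \cite[Corollary 1.1]{EG} proved $C^{1+\alpha}$ rigidity for real-analytic maps of bounded type with two cubic critical points and the same \emph{signature}. The signature records the rotation number, the criticalities, and the invariant measures of the arcs between critical points. See \cite{GY,E} for later developments. The case $\ell=2$ of the next statement shows that their conclusion cannot be improved to $C^\infty$.

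\begin{corollary}\label{coro}
For every $\ell\geq1$ there are $\alpha_\ell>0$ and two real-analytic circle homeomorphisms with rotation number $\gamma$, with exactly $\ell$ critical points, all cubic, and with the same signature, which are not $C^{1+\alpha_\ell}$ conjugate. One can take $\alpha_\ell\to0$ as $\ell\to\infty$.
\end{corollary}

\subsection{Strategy of the proof} We start from the principle, due to \cite{dFdM} and developed for two critical points in \cite{EG}, that the speed of convergence of renormalization governs the regularity of the conjugacy. In \cite{EG} it rests on a key estimate: at the $n$-th scale around a critical point, the conjugacy is exponentially close to the identity. We use the principle backwards. A $C^{1+\alpha}$ conjugacy satisfies such an estimate, and comparing the two maps at the critical \emph{value} gives the explicit rate $\lambda^{d\alpha n}$, where $\lambda$ is the scaling ratio of the golden mean fixed point. This sharpens \cite[Proposition 2.2]{dFdM} and \cite[Lemma 3.1]{EG}.

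It remains to show that renormalization cannot contract so fast. Its derivative is a compact operator, and it might have no nonzero eigenvalues apart from the unstable one and those due to changes of coordinates or to lack of commutation. We exclude this by computing traces. The first two traces are explicit functions of $\lambda$, and a cross-ratio inequality shows that they are incompatible with so small a spectrum. When $d$ is large, the critical point contributes a term of size $d/n$ to the $n$-th trace for even $n$, while the trace norm is $O(d)$. This forces many eigenvalues of modulus close to one or larger.

Several tools are borrowed. Trace formulas for renormalization were used for period doubling by Christiansen, Cvitanovi\'c and Rugh \cite{CCR}; see also \cite{JMS}. Traces give lower bounds for the spectrum of expanding maps in \cite{BN}. The study of the fixed point through Pick functions is due to Eckmann and Epstein \cite{EE}, and the trivial eigenvalues are familiar from \cite{FKS,ORSS}.

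\subsection*{Brief summary} Section \ref{secprel} describes the fixed point and the renormalization operator near it. Section \ref{secred} reduces our results to a dynamical statement, Theorem \ref{thmC}, and a spectral one, Theorem \ref{thmD}. These are proved in Sections \ref{secC} and \ref{secD} respectively.

\section{Preliminaries}\label{secprel}

Throughout, $d\geq3$ is odd, $P(x)=x^d$ and $\D_R=\{z\in\C:|z|<R\}$. In Sections \ref{secprel} to \ref{secD}, the letters $c$ and $C$ denote positive constants \emph{independent of $d$}, unless stated otherwise. For a local diffeomorphism $\phi$ and a vector field $W$ we write $\phi^*W=(W\circ\phi)/\phi'$ and $\phi_*=(\phi^{-1})^*$.

\subsection{The golden mean fixed point} Let $(\eta,\xi)$ be a real-analytic critical commuting pair \cite{dFdM,EG}. Thus $\xi$ and $\eta$ are increasing maps defined near $[\eta(0),0]$ and $[0,\xi(0)]$ respectively, they commute near $0$, and $0$ is their only critical point. When the rotation number is $\gamma$, we put
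\[
f_0=\xi,\qquad f_1=\eta,\qquad f_{n+2}=f_{n+1}\circ f_n,\qquad s_n=f_n(0).
\]
The $n$-th renormalization is the pair $(f_{n+1},f_n)$ rescaled by $s_n$. We use the following known theorem.

\begin{theorem}\label{thmfixed}
For each odd $d\geq3$ there are $\lambda,\theta\in(0,1)$ and an increasing real-analytic map $g$, defined near $[-1/\lambda,0]$ and with $g(0)=1$, such that the following holds.
\begin{enumerate}
\item The maps $f_n(x)=(-\lambda)^ng\big((-\lambda)^{-n}x\big)$ form the sequence associated with a commuting pair of criticality $d$ and rotation number $\gamma$.
\item The function $U=P\circ g^{-1}$ is real-analytic with positive derivative near $I=[-\lambda,1]$. It extends holomorphically to the upper half-plane, which it maps into itself.
\item For every compact family of real-analytic commuting pairs of criticality $d$ and rotation number $\gamma$, we have $s_{n+1}/s_n=-\lambda+O(\theta^n)$ and $f_n(s_nx)/s_n=g(x)+O(\theta^n)$. The estimates are uniform in the family and on compact subsets of $(-1/\lambda,0]$.
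\end{enumerate}
\end{theorem}

Items (1) and (3) express the exponential convergence of renormalization \cite{dFdM2,KY}, in the uniform version stated in \cite[Section 2]{GMdM}. Item (2) says that the limit belongs to the Epstein class \cite{dFdM2,Yam}; see also \cite{EE}. We set
\[
t=\lambda^d,\qquad a(z)=-\lambda z,\qquad J=(-1/\lambda,\,1/\lambda^{2}).
\]

\subsection{Pick functions} Given an interval $(A,B)$, let $\Pick(A,B)$ be the set of non-constant holomorphic functions on $(\C\setminus\R)\cup(A,B)$ that are real on $(A,B)$ and preserve the upper half-plane. For $\Phi$ in this class there are $b\geq0$ and a positive measure $\nu$ on $\R\setminus(A,B)$ such that
\[
\Phi[x,y]:=\frac{\Phi(y)-\Phi(x)}{y-x}=b+\int\frac{d\nu(s)}{(s-x)(s-y)}\,,
\]
see \cite{D}. For $A<x<y<B$, and any $w$ in the domain, this gives
\begin{gather}
\Phi[x,y]\leq\frac{B-x}{B-y}\,\Phi'(x),\label{P1}\\
\Phi[x,y]^2<\Phi'(x)\,\Phi'(y)\quad\text{unless $\Phi$ is M\"obius},\label{P2}\\
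|\Phi'(w)|\leq\Phi'(x)\sup_{s\in\R\setminus(A,B)}\frac{|s-x|^2}{|s-w|^2}\,.\label{P3}
\end{gather}
By the Schwarz lemma, $\Phi$ maps the round disc with diameter $(x,y)$ into the round disc with diameter $(\Phi(x),\Phi(y))$.

\subsection{Bounds for the fixed point} Using the principal root, define
\[
\psi(z)=\lambda\big(-U(-\lambda z)\big)^{1/d},\qquad\chi(z)=\lambda^{-2}\psi(-\lambda z).
\]

\begin{lemma}\label{lemeq}
Both $U$ and $\psi$ belong to $\Pick(J)$, and $\psi(J)\subset(0,\lambda^{-2})$. Moreover,
\begin{equation}\label{funeq}
U=t^{-2}\,U\circ\psi\quad\text{everywhere},\qquad U=-t^{-1}\,U\circ\chi\quad\text{near $1$},
\end{equation}
and we have
\begin{gather*}
U(1)=0,\qquad U(\lambda^2)=-t,\qquad U(-\lambda)=-1/t,\qquad U'(\lambda^2)=d\,t^2/\lambda^2,\\
\psi(1)=1,\qquad\psi(-\lambda)=\lambda^2,\qquad\psi'(1)=t^2,\qquad\psi'(-\lambda)=\lambda t.
\end{gather*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemeq}]
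Evaluating $f_2=f_1\circ f_0=f_0\circ f_1$ at $0$ gives $g(-1/\lambda)=-\lambda$ and $g(-\lambda)=\lambda^2$. This yields the listed values of $U$ and $\psi$. Inverting the same two identities gives \eqref{funeq} near $z=1$. Since $\psi$ preserves the two half-planes and $\chi$ exchanges them, both equations persist off the real axis.

For $z\in(-1/\lambda,1]$ we have $-\lambda z\in[-\lambda,1)$ and $\psi(z)\in(0,1]$, so the first equation continues $U$ across this interval. For $z\in[1,\lambda^{-2})$ we have $\lambda^2z\in[\lambda^2,1)$ and $\chi(z)\in(0,1]$, so the second equation does the same. Hence $U\in\Pick(J)$, and then $\psi\in\Pick(J)$.

Differentiating \eqref{funeq} at $1$ gives $\psi'(1)=t^2$ and $\chi'(1)=-t$. The latter gives $\psi'(-\lambda)=\lambda t$. It also gives the value of $U'(\lambda^2)$, because $\chi(z)^d=-U(\lambda^2z)/t$. Finally, $\psi(z)<z$ on $(1,\lambda^{-2})$. Indeed this holds near $1$, and at a first fixed point beyond $1$ equation \eqref{funeq} would force $U$ to vanish.
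\end{proof}

\begin{lemma}\label{lemt}
We have $c\leq t\leq e^{-1/4}$, and hence $c/d\leq1-\lambda\leq C/d$. Moreover $t\neq1-\lambda^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemt}]
Apply \eqref{P1} to $U$, with $x=\lambda^2$ and $y=1$. We get $t/(1-\lambda^2)\leq(1+\lambda^2)\,d\,t^2/\lambda^2$. Therefore
\[
1\leq t^{-1/3}\leq\lambda^2/t\leq d\,(1-\lambda^4)\leq4\log(1/t),
\]
which proves both bounds on $t$.

The map $\psi$ sends the upper half-plane into a sector of angle $\pi/d$, so it is not M\"obius. Applying \eqref{P2} on $[-\lambda,1]$ gives $(1-\lambda)^2<\lambda t^3$. Suppose that $t=1-\lambda^2$. Then
\[
Q(\lambda):=\lambda(1-\lambda)(1+\lambda)^3>1.
\]
Also $\lambda^3+\lambda^2\geq\lambda^d+\lambda^2=1$, so $\lambda\geq\lambda_0$, where $\lambda_0>3/4$ is the positive solution of $\lambda_0^3+\lambda_0^2=1$. Now $1+\lambda_0=\lambda_0^{-2}$ and $1-\lambda_0=\lambda_0^5$, so $Q(\lambda_0)=1$. Since $Q$ decreases on $[3/4,1]$, this is a contradiction.
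\end{proof}

Fix the radii
\[
R=\lambda^{-1/2},\qquad R_1=1+\tfrac56(R-1),\qquad R_0=\tfrac12(R_1+R).
\]
By Lemma \ref{lemt}, both $1-R_1/R_0$ and $1-R_0/R$ are at least $c/d$. Differentiating \eqref{funeq} and the identity $\psi(z)^d=-tU(-\lambda z)$, we obtain two expressions for one function:
\begin{equation}\label{omega}
\omega(z):=-\frac{U'(\psi(z))}{t\,d\,\psi(z)^{d-1}}=\frac{U'(z)}{-\lambda\,U'(-\lambda z)}\,.
\end{equation}

\begin{lemma}\label{lemdisc}
We have $\psi(\overline{\D_R})\subset\D_{R_1}$, and $|\omega|\leq C$ on $\D_R$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemdisc}]
The set $\psi(\overline{\D_R})$ lies in the closed disc $\Delta$ with diameter $[\psi(-R),\psi(R)]$, and $\psi(-R)>0$. By \eqref{P1},
\[
\psi(R)-1\leq t^2\,\frac{R^4-1}{R^4-R}\,(R-1)\leq\tfrac43e^{-1/2}(R-1)<R_1-1.
\]
This proves the first claim.

By \eqref{P3} we have $U'(\lambda^2)\leq4U'(x)$ for $x\in[\lambda^2,1]$. Hence $-U(\lambda^{1/2})\geq(1-\lambda^{1/2})\,d\,t^2/4\geq c$, and so $\psi(-R)^d=-tU(\lambda^{1/2})\geq c$. It follows that every $w\in\Delta$ satisfies $|w|^{d-1}\geq c$ and $|w-\lambda^2|\leq C/d$. Its distance to $\R\setminus J$ is at least $c/d$. Now \eqref{P3} gives $|U'(w)|\leq CU'(\lambda^2)\leq Cd$, and \eqref{omega} gives the second claim.
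\end{proof}

\subsection{The renormalization operator}\label{secop} To any sequence of increasing maps with $f_{n+2}=f_{n+1}\circ f_n$ we associate the functions
\begin{equation}\label{Un}
U_n(z)=(-t)^{-n}\,P\circ f_n^{-1}\big((-\lambda)^nz\big).
\end{equation}
They satisfy
\begin{equation}\label{rec}
U_{n+2}(z)=t^{-2}\,U_n\Big(\lambda\big(-U_{n+1}(-\lambda z)\big)^{1/d}\Big).
\end{equation}
Let $\cH=H^2(\D_{R_0})\times H^2(\D_R)$, where we take the Hardy spaces of functions with real Taylor coefficients. Spectra refer to the complexification. Define $\cR(U_0,U_1)=(U_1,U_2)$ by \eqref{rec}, so that $\zeta_*=(U,U)$ is a fixed point.

Choose $R'\in(R,1/\lambda)$ with $\psi(\overline{\D_{R'}})\subset\D_{R_1}$. Since $U$ omits $[0,\infty)$ on the unit disc, the function $U_2$ is holomorphic and uniformly bounded on $\D_{R'}$ for all $(U_0,U_1)$ in some ball around $\zeta_*$. The operator $\cR$ is analytic on this ball. Its derivative at $\zeta_*$ is the compact operator
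\begin{equation}\label{L}
\cL(V_0,V_1)=\big(V_1,\ \omega\cdot V_1\circ a+t^{-2}\,V_0\circ\psi\big).
\end{equation}
Near $I$ we identify $V_i$ with the vector field $W_i=V_i/U'$. By \eqref{funeq} and \eqref{omega}, the operator becomes
\[
\cL(W_0,W_1)=(W_1,\ a^*W_1+\psi^*W_0).
\]
We now describe two families of eigenvalues of $\cL$.

\smallskip
\noindent\emph{Changes of coordinates.} For $\beta=(\beta_0,\dots,\beta_N)$ with $\beta_0>-1$, put
\[
k_\beta(y)=y\Big(1+\sum_j\beta_jy^j\Big),\qquad\kappa_\beta=P^{-1}\circ k_\beta\circ P,\qquad\beta\cdot U=k_\beta^{-1}\circ U\circ\kappa_\beta,
\]
and let $\beta^{(n)}=\big((-t)^{jn}\beta_j\big)_j$. The map $\kappa_\beta$ is analytic near $0$. Replacing every $f_n$ by $\kappa_\beta^{-1}\circ f_n\circ\kappa_\beta$ replaces $U_n$ by $\beta^{(n)}\cdot U_n$. Differentiating at $\beta=0$, we find that
\[
\mathbf v_j=\big(v_j,\,(-t)^jv_j\big),\qquad v_j(z)=\tfrac1d\,U'(z)\,z^{dj+1}-U(z)^{j+1},
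\]
is an eigenvector of $\cL$ with eigenvalue $(-t)^j$, for each $j\geq0$. It is nonzero because $v_j(1)\neq0$.

\smallskip
\noindent\emph{Lack of commutation.} The linearized commutator is the germ at $z=1$ of the vector field
\[
\cK(W_0,W_1)=(a^*-\chi^*)\,W_1+(\psi^*-a^*a^*)\,W_0.
\]
Near $1$ we have $\psi=\chi\circ\chi$, by \eqref{funeq}, and $\psi\circ a=a^2\circ\chi$. Hence
\begin{equation}\label{KL}
\cK\cL(W_0,W_1)=(\psi^*-\chi^*a^*)\,W_1+(a^*\psi^*-\chi^*\psi^*)\,W_0=-\chi^*\cK(W_0,W_1).
\end{equation}
In the coordinate $y=U(z)$ the map $\chi$ is $y\mapsto-ty$. So $-\chi^*$ is diagonal on the monomials $y^{j+1}\partial_y$, with eigenvalues $-(-t)^j$ for $j\geq-1$. Every finite jet at $1$ is attained by $\cK$: take $W_0=0$, and a polynomial $W_1$ with a suitable jet at $-\lambda$ and a zero of high order at $1$. These numbers are therefore eigenvalues of $\cL$ as well. The two families are disjoint, so \eqref{KL} gives $\cK\mathbf v_j=0$.

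\begin{definition}\label{deffree}
The \emph{trivial eigenvalues} are $(-t)^j$ for $j\geq0$ and $-(-t)^j$ for $j\geq-1$. List the nonzero eigenvalues of $\cL$ with algebraic multiplicity, and delete one copy of each trivial eigenvalue. The remaining ones are called \emph{free}.
\end{definition}

\section{A reduction of Theorems \ref{thmA} and \ref{thmB}}\label{secred}

For any $\alpha>0$, put $N=\lceil\alpha\rceil-1$. A map is $C^{1+\alpha}$ if it has $N+1$ derivatives and the last one is $(\alpha-N)$-H\"older.

\begin{maintheorem}\label{thmC}
Let $\alpha>0$ and $m\geq1$. Suppose that $\cL$ has at least $m+1$ free eigenvalues of modulus greater than $t^\alpha$. Then there is a continuous family $\{f^p\}$ of critical circle maps with criticality $d$ and rotation number $\gamma$, indexed by a ball in $\R^m$, with the following property. For $p\neq p'$, the conjugacy between $f^p$ and $f^{p'}$ that matches the critical points is not $C^{1+\alpha}$ near the critical value.
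\end{maintheorem}

\begin{maintheorem}\label{thmD}
For every odd $d\geq3$ the operator $\cL$ has at least two free eigenvalues. For $\alpha\in(0,1)$, the number of free eigenvalues of modulus greater than $t^\alpha$ is at least
\[
d\,\exp\Big(-\frac C\alpha\log\frac2\alpha\Big)-3.
\]
\end{maintheorem}

A conjugating diffeomorphism sends critical points to critical points. It also preserves orientation, since $\gamma\neq1-\gamma$. So Theorem \ref{thmA} follows from Theorem \ref{thmC} and the second part of Theorem \ref{thmD}. Theorem \ref{thmB} follows from the first part, by taking $m=1$ and $\alpha$ large.

\begin{proof}[Proof of Corollary \ref{coro}]
Let $d=3^\ell$, and let $f$ be a map from the family of Theorem \ref{thmC}. Denote its critical point by $c_0$, and put $c_j=f^j(c_0)$. Choose an analytic coordinate $x$ at $c_0$ in which $f$ is $x^d$ followed by an analytic diffeomorphism.

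For $1\leq j<\ell$, replace the chart at $c_j$ by $(x\circ f^{-j})^{3^j}$. Away from $c_j$ this is compatible with the old charts, so we obtain a new real-analytic circle. On it, $f$ is analytic, with cubic critical points $c_0,\dots,c_{\ell-1}$ and no others. Its signature depends only on $\ell$.

A $C^{1+\alpha}$ conjugacy between two of the new maps preserves the critical orbit segment, so it sends $c_0$ to $c_0$. It is $C^{1+\alpha}$ near $c_\ell$, where the charts were not changed. In the old charts $f^{\ell-1}$ is a local diffeomorphism from $c_1$ to $c_\ell$, so the conjugacy is $C^{1+\alpha}$ near $c_1$ in those charts. Now apply Theorems \ref{thmC} and \ref{thmD}.
\end{proof}

\section{Traces and free eigenvalues}\label{secD}

This section proves Theorem \ref{thmD}. We use two facts about a trace class operator with eigenvalues $\mu_i$, see \cite{S}. The sum $\sum|\mu_i|$ is at most the trace norm (Weyl), and $\sum\mu_i^n$ is the trace of the $n$-th power (Lidskii).

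\begin{lemma}\label{lemnorm}
The trace norm of $\cL$ is at most $Cd$, and its spectral radius is at most $C$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemnorm}]
The vectors $((z/R_0)^k,0)$ and $(0,(z/R)^k)$, for $k\geq0$, form an orthonormal basis of $\cH$. By Lemma \ref{lemdisc}, their images have norms at most $t^{-2}(R_1/R_0)^k$ and $(R_0/R)^k+C\lambda^k$ respectively. Summing over $k$ gives the first bound.

An eigenvector with eigenvalue $\mu\neq0$ has the form $(V,\mu V)$, where $V\in H^2(\D_R)$ and
\[
\mu^2V=\mu\,\omega\cdot V\circ a+t^{-2}\,V\circ\psi.
\]
Both $a$ and $\psi$ map $\overline{\D_{R_0}}$ into itself. Taking the supremum on this disc gives $|\mu|^2\leq C|\mu|+t^{-2}$.
\end{proof}

\begin{lemma}\label{lemtrace}
We have
\[
\tr\cL=-\frac1{\lambda(1+\lambda)}\,,\qquad\tr\cL^2=\frac1{\lambda^2(1-\lambda^2)}+\frac2{t^2(1-t^2)}\,,
\]
and $\tr\cL^n\geq c\,d/n$ for every even $n$.
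\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemtrace}]
Expand $\cL^n$ as a $2\times2$ block matrix. Each diagonal block is a sum of operators $V\mapsto u\cdot V\circ\phi$. Here $\phi$ is a composition of $i$ copies of $a$ and $j$ copies of $\psi$, with $i+2j=n$, and it maps the closed disc into its interior. Such an operator has trace $u(z_\phi)/(1-\phi'(z_\phi))$, where $z_\phi$ is the fixed point of $\phi$, see \cite{R}.

The point $z_\phi$ is real. The description of $\cL$ by vector fields gives $u=U'/(\phi'\cdot U'\circ\phi)$, so the trace equals
\[
\frac1{\phi'(z_\phi)\,\big(1-\phi'(z_\phi)\big)}\,.
\]
For $n=1$ the only map is $a$. For $n=2$ we get $a^2$ once and $\psi$ twice, and $\psi'(1)=t^2$. This gives the two formulas.

If $n$ is even then $i$ is even, so $0<\phi'(z_\phi)<1$ and every term is positive. Keeping only $\phi=a^n$, we get
\[
\tr\cL^n\geq\frac1{1-\lambda^n}\geq\frac1{n(1-\lambda)}\geq\frac{c\,d}n\,.\qedhere
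\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
The trivial eigenvalues have sum $1/t$, and their squares have sum $t^{-2}+2/(1-t^2)$. By Lemma \ref{lemtrace}, the first two power sums of the free eigenvalues are
\begin{equation}\label{powersums}
\Sigma_1=-\frac1{\lambda(1+\lambda)}-\frac1t\,,\qquad\Sigma_2=\frac1{\lambda^2(1-\lambda^2)}+\frac1{t^2}\,.
\end{equation}
If there were at most one free eigenvalue, we would have $\Sigma_2=\Sigma_1^2$. But
\[
\Sigma_2-\Sigma_1^2=\frac2{\lambda(1+\lambda)}\Big(\frac1{1-\lambda^2}-\frac1t\Big),
\]
which is nonzero by Lemma \ref{lemt}. This proves the first part.

Now let $\alpha\in(0,1)$, and let $M$ be the number of eigenvalues of modulus greater than $t^\alpha$. Recall that $t^\alpha\leq e^{-\alpha/4}$. For even $n$, Lemmas \ref{lemnorm} and \ref{lemtrace} give
\[
\frac{c\,d}n\leq\tr\cL^n\leq M\,C^n+Cd\,e^{-\alpha(n-1)/4}.
\]
Let $n$ be the least even number for which the last term is at most $cd/(2n)$. Then $n=O\big(\alpha^{-1}\log(2/\alpha)\big)$, with a constant independent of $d$, and $M\geq cd/(2nC^n)$. Exactly three trivial eigenvalues, namely $1/t$, $1$ and $-1$, have modulus greater than $t^\alpha$. The second part follows.
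\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{secC}

From now on $d$ and $\alpha$ are fixed, and constants may depend on them. Choose $\varrho>t^\alpha$ so that $\cL$ has no eigenvalue with modulus in $(t^\alpha,\varrho]$. Let $E$ be the finite-dimensional spectral subspace of the eigenvalues of modulus greater than $\varrho$, and let $\Pi$ be the spectral projection onto $E$. With $N=\lceil\alpha\rceil-1$, put
\[
E_0=\operatorname{span}\{\mathbf v_0,\dots,\mathbf v_N\}\ \subset\ Z=E\cap\ker\cK.
\]
By \eqref{KL}, we have $\cL Z=Z$, and $\cK(E)$ is spanned by those monomials $y^{j+1}\partial_y$ that it contains, all of which have $t^j>\varrho$. The hypothesis of Theorem \ref{thmC} therefore gives
\begin{equation}\label{dimZ}
\dim Z/E_0\geq m+1.
\end{equation}

\subsection{From commuting pairs to circle maps} Let $(\eta,\xi)$ be the fixed pair. Both maps are analytic diffeomorphisms precomposed with $P$. Hence $G=\xi\circ\eta^{-1}$ is an analytic diffeomorphism from a neighbourhood of $-\lambda$ to a neighbourhood of $1$. By commutation, $G=\eta^{-1}\circ\xi$ as well.

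Gluing the ends of $I$ by $G$ gives a real-analytic circle $S$. The pair induces on $S$ a critical circle map $f_*$ with criticality $d$ and rotation number $\gamma$. This is the usual gluing construction, see \cite{dFdM}.

Let $X$ be a small analytic vector field on $S$, that is, a $G$-invariant field near $I$. Let $e^X$ be its time-one map. The circle map $e^X\circ f_*$ is induced by the commuting pair $(e^X\circ\eta,\,e^X\circ\xi)$. For this pair, formula \eqref{Un} defines $U_0$ near $[\lambda^2,1]$ and $U_1$ near $I$. Since $\psi(I)=[\lambda^2,1]$, this is enough to run the recursion \eqref{rec} near $I$. The derivative of $(U_0,U_1)$ in the direction $X$ is $-\mathbf w_X$, where, in terms of vector fields,
\[
\mathbf w_X=(X,\,a^*X).
\]

\begin{lemma}\label{lemdomain}
Let $(U_0,U_1)$ be holomorphic near $[\lambda^2,1]$ and $I$ respectively. Suppose that it depends analytically on finitely many parameters, and equals $\zeta_*$ at the origin. Then for each large $n$, and for small parameters, $U_n$ is holomorphic on $\D_{R'}$ and analytic in the parameters. Likewise, $\cL^n$ sends any pair of vector fields analytic near these intervals into $\cH$, for all large $n$.
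\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemdomain}]
Let $\Omega=(\C\setminus\R)\cup J$, and let $\Omega_s$ be the hyperbolic $s$-neighbourhood of $I$ in $\Omega$. Choose $s_*$ with $\overline{\D_{R'}}\subset\Omega_{s_*}$. The maps $a$ and $\psi$ send $I$ into $I$, and $\Omega$ into a proper subset of $\Omega$. So there is $q<1$ such that both send $\Omega_s$ into $\Omega_{q^2s}$ for all $s\leq s_*$.

If $U_n$ and $U_{n+1}$ are defined on $\Omega_s$, then for small parameters \eqref{rec} defines $U_{n+2}$ on $\Omega_{\min\{s/q,\,s_*\}}$. Finitely many steps reach $\Omega_{s_*}$. The same argument applies to $\cL$.
\end{proof}

\begin{lemma}\label{lemreal}
For each $\mathbf w\in Z$ there is an analytic vector field $X$ on $S$ such that $\Pi\cL^n\mathbf w_X-\cL^n\mathbf w\in E_0$ for all large $n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemreal}]
Write $\mathbf w=(W_0,W_1)$. Let $Y_0=W_0$ near $[\lambda^2,1]$, and $Y_1=a_*W_1$ near $[-\lambda,\lambda^2]$. Pushing the equation $\cK\mathbf w=0$ forward by $a^2$, we get $Y_1+\eta_*Y_0=Y_0+\xi_*Y_1$ near $\lambda^2$. Pulling back by $\xi$ gives
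\[
\xi^*(Y_0-Y_1)=G^*Y_0-Y_1=:Y\qquad\text{near }-\lambda.
\]

Glue the ends of $P(I)=[-t,1]$ by $\widetilde G=P\circ G\circ P^{-1}$. The additive Cousin problem is solvable on a real-analytic circle. So there is an analytic field $\tilde u$ near $[-t,1]$ with $\widetilde G^*\tilde u-\tilde u=P_*Y$ near $-t$. Subtracting a multiple of a nowhere vanishing $\widetilde G$-invariant field, we may assume that $\tilde u(0)=0$.

Then $u=P^*\tilde u$ is analytic near $I$, and $G^*u-u=Y$. The fields $\xi_*u$ and $\eta_*u$ are analytic too, since $\xi$ and $\eta$ factor through $P$. Consider
\[
Y_0-u+\xi_*u\quad\text{near }[\lambda^2,1],\qquad Y_1-u+\eta_*u\quad\text{near }[-\lambda,\lambda^2].
\]
These fields agree near $\lambda^2$, because the pull-back of their difference by $\xi$ is $Y+u-G^*u=0$. They match under $G$, because $G^*\xi_*u=\eta_*u$ and $G^*Y_0-Y_1-G^*u+u=0$. So they define an analytic field $X$ on $S$.

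By construction, $\mathbf w-\mathbf w_X$ is the infinitesimal effect of conjugating the pair by the flow of $u$. Write $\tilde u(y)=\sum_{j\geq0}b_jy^{j+1}$ near $0$. As in Section \ref{secop}, for large $n$ we get
\[
\cL^n(\mathbf w-\mathbf w_X)=\sum_{j\geq0}b_j(-t)^{jn}\,\mathbf v_j,
\]
with convergence in $\cH$. Since $\Pi\mathbf v_j=0$ for $j>N$, the lemma follows.
\end{proof}

Fix a positive analytic field $X_0$ on $S$. Apply Lemma \ref{lemreal} to a basis of $Z$, and take $n_0$ large enough for Lemmas \ref{lemdomain} and \ref{lemreal}. By \eqref{dimZ}, we can select $X_1,\dots,X_m$ among the resulting fields so that, with $\mathbf e_i=\cL^{n_0}\mathbf w_{X_i}$,
\begin{equation}\label{indep}
\Pi\mathbf e_1,\dots,\Pi\mathbf e_m\quad\text{are linearly independent modulo}\quad E_0+\R\,\Pi\mathbf e_0.
\end{equation}

Consider the circle maps $e^{\sigma X_0}\circ e^{\sum p_iX_i}\circ f_*$, for small $\sigma\in\R$ and $p\in\R^m$. Their $\sigma$-derivative is bounded below by a positive constant, and their $p$-derivatives are bounded. The rotation number is continuous and monotone, and strictly monotone at irrational values \cite[Chapter I]{dMvS}. So there is a unique small $\sigma=\sigma(p)$ for which the rotation number is $\gamma$, and
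\begin{equation}\label{lip}
\sigma(0)=0,\qquad|\sigma(p)-\sigma(p')|\leq C|p-p'|.
\end{equation}
Let $f^p$ be the corresponding map. We write $f^p_n$, $s^p_n$ and $U^p_n$ for its associated objects, and put $\zeta^p_n=(U^p_n,U^p_{n+1})$.

\subsection{The key estimate} Fix $R''\in(R,R')$, and let $I_0=[0,\lambda^2]$.

\begin{lemma}\label{lemnear}
As $p\to0$, we have $s_n^p/(-\lambda)^n\to1$ and $\sup_{\D_{R''}}|U^p_n-U|\to0$, uniformly in $n\geq n_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemnear}]
By Theorem \ref{thmfixed}(3), the sequence $\log\big(s_n^p/(-\lambda)^n\big)$ is Cauchy, uniformly in $p$. Each of its terms tends to $0$ as $p\to0$. This proves the first claim. In the same way, Theorem \ref{thmfixed}(3) and continuity in $p$ for fixed $n$ show that $U_n^p\to U$ on $I_0$, uniformly in $n\geq n_0$.

If $\zeta^p_n$ lies in the ball of Section \ref{secop}, then $U^p_{n+2}$ is bounded on $\D_{R'}$ by a fixed constant. By normality, a function with this bound that is close enough to $U$ on $I_0$ is as close as we wish to $U$ on $\D_{R''}$. The second claim follows by induction on $n$, starting from Lemma \ref{lemdomain}.
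\end{proof}

\begin{proposition}[Key estimate]\label{propkey}
Let $h$ satisfy $h\circ f^p=f^{p'}\circ h$ and $h(0)=0$, and suppose that $h$ is $C^{1+\alpha}$ near the critical value. Then there is $\beta\in\R^{N+1}$ such that
\[
\sup_{I_0}\big|\beta^{(n)}\cdot U_n^{p'}-U_n^p\big|=O(t^{\alpha n})\qquad\text{as }n\to\infty.
\]
Moreover, $\beta_0$ is arbitrarily small if $p$ and $p'$ are small enough.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{propkey}]
Near $0$ we have $f^p=\Phi_p\circ P$, where $\Phi_p$ is an analytic diffeomorphism. Hence $P\circ h\circ P^{-1}=\Phi_{p'}^{-1}\circ h\circ\Phi_p$ is $C^{1+\alpha}$ near $0$. Let $k_\beta$ be its Taylor polynomial of degree $N+1$, so that the remainder is $O(|y|^{1+\alpha})$. Since $h(s_n^p)=s_n^{p'}$, we have $1+\beta_0=\lim(s_n^{p'}/s_n^p)^d$. So $\beta_0$ is small by Lemma \ref{lemnear}.

The map $H=\kappa_\beta^{-1}\circ h$ satisfies $H(x)=x\big(1+O(|x|^{d\alpha})\big)$. Its rescalings $H_n(x)=(-\lambda)^{-n}H((-\lambda)^nx)$ therefore satisfy $H_n(x)=x\big(1+O(t^{\alpha n})\big)$ on bounded sets. Since $H$ conjugates $f^p_n$ to $\kappa_\beta^{-1}\circ f_n^{p'}\circ\kappa_\beta$, we have on $I_0$
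\[
\big(\beta^{(n)}\cdot U_n^{p'}\big)\circ H_n=\big(P\circ H_n\circ P^{-1}\big)\circ U_n^p.
\]
For large $n$, the functions $\beta^{(n)}\cdot U_n^{p'}$ have uniformly bounded derivatives near $I_0$. The estimate follows.
\end{proof}

\subsection{Slowly converging orbits} Choose $\varrho_-<\varrho<\varrho_+$ and an equivalent norm on $\cH$ with the following properties. The norm is the sum of the norms of the components in $E$ and $\ker\Pi$. The operator $\cL$ multiplies norms by at least $\varrho_+$ on $E$, and by at most $\varrho_-$ on $\ker\Pi$. For $K\geq1$ define the cone
\[
\mathcal C_K=\big\{\mathbf w\neq0:\ \|\mathbf w-\Pi\mathbf w\|\leq K\,\|\Pi\mathbf w\|\big\}.
\]

\begin{lemma}\label{lemcone}
For each $K\geq1$ there is $\varepsilon>0$ with the following property. Suppose that two forward orbits of $\cR$ stay in the $\varepsilon$-ball around $\zeta_*$, and that their differences $\mathbf w_n$ satisfy $\mathbf w_0\in\mathcal C_K$. Then $\liminf\varrho^{-n}\sup_{I_0}|\mathbf w_n|>0$.
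\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemcone}]
We have $\mathbf w_{n+1}=\cL\mathbf w_n+O(\varepsilon\|\mathbf w_n\|)$. Put $x_n=\|\Pi\mathbf w_n\|$ and $y_n=\|\mathbf w_n-\Pi\mathbf w_n\|$. If $y_n\leq Kx_n$ and $\varepsilon$ is small, then
\[
x_{n+1}\geq\varrho\,x_n,\qquad\frac{y_{n+1}}{x_{n+1}}\leq\frac{\varrho_-}{\varrho}\,\frac{y_n}{x_n}+CK\varepsilon\leq K.
\]
By induction, $x_n\geq\varrho^nx_0$ and $\limsup y_n/x_n\leq C'K\varepsilon$. The supremum on $I_0$ is a continuous seminorm on $\cH$. It is a norm on the finite-dimensional space $E$, whose elements are analytic. For small $\varepsilon$ and large $n$, it is thus at least $c\,x_n$ on $\mathbf w_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $p\neq p'$ be small. Suppose that the conjugacy is $C^{1+\alpha}$ near the critical value, and let $\beta$ be given by Proposition \ref{propkey}. Put
\[
\tilde\zeta_n=\big(\beta^{(n)}\cdot U_n^{p'},\ \beta^{(n+1)}\cdot U_{n+1}^{p'}\big),\qquad\mathbf w_n=\tilde\zeta_n-\zeta_n^p.
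\]
We give $\R^{N+1}$ the maximum norm, so that $|\beta^{(n)}|$ decreases to $|\beta_0|$.

The constants are chosen in the following order. First comes $K$, which depends only on \eqref{indep} and \eqref{lip}. Then comes $\varepsilon$ from Lemma \ref{lemcone}, then a small $\delta>0$, and last the bound on $|p|$ and $|p'|$. In particular we may assume that $|\beta_0|<\delta$.

Let $n_1\geq n_0$ be the first index with $|\beta^{(n_1)}|\leq\delta$. By Lemma \ref{lemnear}, both $(\zeta_n^p)_{n\geq n_1}$ and $(\tilde\zeta_n)_{n\geq n_1}$ are orbits of $\cR$ in the $\varepsilon$-ball around $\zeta_*$. We claim that $\mathbf w_{n_1}\in\mathcal C_K$. There are two cases.

\begin{enumerate}
\item[1)] $n_1>n_0$. Then $t^N\delta\leq|\beta^{(n_1)}|\leq\delta$, and Lemma \ref{lemnear} gives
\[
\mathbf w_{n_1}=\sum_j\beta_j^{(n_1)}\mathbf v_j+O(\delta^2)+o(1)\qquad\text{as }p,p'\to0.
\]
The sum belongs to $E$ and has norm comparable to $\delta$. So $\mathbf w_{n_1}\in\mathcal C_1\subset\mathcal C_K$.

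\item[2)] $n_1=n_0$. The point $\tilde\zeta_{n_0}$ is a $C^1$ function of $(p',\sigma(p'),\beta^{(n_0)})$, and $\zeta_{n_0}^p$ is its value at $(p,\sigma(p),0)$. Put $D=|p-p'|+|\beta^{(n_0)}|>0$. By \eqref{lip},
\[
\mathbf w_{n_0}=\sum_{i=1}^m(p_i-p_i')\,\mathbf e_i+\big(\sigma(p)-\sigma(p')\big)\,\mathbf e_0+\sum_j\beta_j^{(n_0)}\mathbf v_j+o(D),
\]
where $o(D)/D\to0$ as $\delta$, $p$ and $p'$ tend to $0$. Let $\mathbf z$ be the image of the linear part under $\Pi$. By \eqref{indep} we have $\|\mathbf z\|\geq c|p-p'|$. Since the $\mathbf v_j$ are linearly independent, \eqref{lip} also gives $\|\mathbf z\|\geq c|\beta^{(n_0)}|-C|p-p'|$. Together these yield $\|\mathbf z\|\geq c'D$. As $\|\mathbf w_{n_0}\|\leq C'D$, the claim holds for any $K\geq\max\{1,2C'/c'\}$.
\end{enumerate}

Lemma \ref{lemcone} now gives $\sup_{I_0}|\mathbf w_n|\geq c\,\varrho^n$ for all large $n$. Since $\varrho>t^\alpha$, this contradicts Proposition \ref{propkey}. So the family $\{f^p\}$, restricted to a small ball, has the required property.
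\end{proof}

\begin{remark}\label{remcubic}
By Theorem \ref{thmC}, $C^2$ rigidity fails for cubic maps as soon as $\cL$ has two free eigenvalues of modulus greater than $t$. For $d=3$, the numerical values in \cite{FKS,ORSS} are $1/\lambda\approx1.2886$, so that $t\approx0.467$, and $-2.8336$ for the unstable eigenvalue. By \eqref{powersums}, the remaining free eigenvalues then have sum close to $-0.03$, and their squares have sum close to $0.72$. This suggests that one of them exceeds $t$ in modulus, but it is not a proof. A rigorous numerical enclosure of that eigenvalue would give Theorem \ref{thmB} with $r=2$ in the cubic case.
\end{remark}

\end{document}
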